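\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{noname}[theorem]{}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\G}{\mathrm{G}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title[Ample classes on the square of an arbitrary curve]
{Ample classes near a fibre \\ on the square of an arbitrary curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every smooth complex projective curve $C$ of genus
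$g\geq 2$, the boundary of the ample cone of $C\times C$, in the span
of the two fibres and the diagonal, has contact of infinite order with
the cone of classes of square zero at the classes of the fibres. The
error is exponentially small, whereas the estimates of Vojta and
Rabindranath leave a polynomial error. The proof constructs K\"ahler
forms that almost solve a homogeneous Monge--Amp\`ere equation.

We deduce that an integral class in this span, of bidegree $(p,q)$
with $q\geq 1$ and $p$ at least a constant times $q\log^2(q+1)$, is
ample exactly when its square is positive. In the same range we obtain
the sharp bound for the trace of a correspondence, and a criterion for
the surjectivity of higher Gaussian maps. We do not prove that the
classes of square zero are themselves nef, but we show that for
infinitely many of them this follows from bounded negativity.
\end{abstract}

\maketitle
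\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this article is the ample cone of the surface
$C\times C$, where $C$ is a smooth, irreducible, complex projective
curve of genus $g\geq 2$. We make no generality assumption on $C$: it
may be hyperelliptic, for instance, or defined over a number field. We
are concerned with the part of the cone that is close to the class of
a fibre of one of the two projections.

\begin{notation}
We write $f_1$, $f_2$, and $\delta$ for the numerical classes of
$\{\mathrm{pt}\}\times C$, $C\times\{\mathrm{pt}\}$, and the diagonal
$\Delta$, and we set $P=\delta-f_1-f_2$. Thus $P\cdot f_1=P\cdot
f_2=0$ and $P^2=-2g$. For real $t>0$, we let
\[
  D_\pm(t) = t f_1+\frac g t\, f_2 \pm P,
\]
and we denote by $b_\pm(t)$ the least real number $b$ such that
$tf_1+bf_2\pm P$ is nef.
\end{notation}

The functions $b_\pm$ determine the ample cone in the span of
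$f_1,f_2,\delta$, which is the whole N\'eron--Severi space when the
Jacobian of $C$ has endomorphism ring $\Z$. The classes $D_\pm(t)$
have square zero, so $b_\pm(t)\geq g/t$, and it is an old problem to
find out how far this is from an equality; see
\cite[Section~1.5]{lazarsfeld}. Fulger and Murayama
\cite[Question~1.3]{FM} ask whether $D_-(t)$ is nef for all $t$ when
$C$ is very general of large genus. For an arbitrary curve, the best
available estimate goes back to Vojta's proof of the Mordell
conjecture over function fields \cite{vojta}, and was extended to both
signs by Rabindranath \cite{rabindranath}. As $t\to\infty$, it reads
\begin{equation}
\label{eq:vojta-asympt}
  0\leq b_\pm(t)-\frac g t \leq \frac{g^2(g-1)}{t^3}+O(t^{-5}).
\end{equation}
This leaves open the asymptotic expansion of $b_\pm$ from the order
$t^{-3}$ on, and whether it depends on the curve. Our main result
gives the whole expansion, which is the same for all curves.

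\begin{theorem}
\label{t:main}
Let $C$ be a smooth complex projective curve of genus $g\geq 2$. There
exist constants $c,t_0>0$, depending on $C$, such that for all real
$t\geq t_0$ the two classes
\[
  t f_1+\left(\frac g t+e^{-ct}\right) f_2 \pm P
\]
are ample. In particular, $0\leq b_\pm(t)-g/t<e^{-ct}$.
\end{theorem}

This is a special case of Theorem~\ref{t:product}, which concerns
products of two possibly distinct curves. The proof is analytic: we
exhibit a K\"ahler form in the class under consideration.

\bigskip
An exponentially small error is invisible to integral classes of
moderate size, and for these we obtain exact statements. The
\emph{bidegree} $(p,q)$ and the \emph{trace} $\tau$ of a class $D$ on
$C\times C$ are defined by
\[
  p=D\cdot f_2,\qquad q=D\cdot f_1,\qquad
  \tau=p+q-D\cdot\delta=-D\cdot P.
\]
Effective classes satisfy the classical estimate $\tau^2\leq 4g^2pq$
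of Castelnuovo and Weil, with equality for the diagonal. When the
bidegree is unbalanced, one gains a factor $g$.

\begin{theorem}
\label{t:integral}
Let $C$ be as in Theorem~\ref{t:main}. There exists a constant $A>0$,
depending on $C$, with the following property. Let $D$ be the class of
a line bundle on $C\times C$, with trace $\tau$ and with bidegree
$(p,q)$ such that
\begin{equation}
\label{eq:range}
  q\geq 1 \quad\text{and}\quad p\geq A\,q\log^2(q+1).
\end{equation}
\begin{enumerate}[label={\rm(\alph*)}]
\item If $D$ is pseudo-effective, then $\tau^2\leq 4gpq$.
\item Assume that $D=pf_1+qf_2+kP$ with $k\in\Z$. Then $D$ is
  pseudo-effective if and only if $D^2\geq 0$, and it is ample if and
  only if $D^2>0$.
\end{enumerate}
\end{theorem}

\noindent
The classes of square zero in (b) show that the bound in (a) is sharp.
Part~(b) applies to all correspondences with valence, hence to all
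curves on $C\times C$ if the Jacobian has endomorphism ring $\Z$. It
tells us that such a curve, if irreducible with negative
self-intersection, satisfies $p<Aq\log^2(q+1)$; so there are only
finitely many of them for each $q$.

By Kodaira vanishing, we get a statement on the higher Gaussian maps
$\Phi^k_{L,M}$ of two line bundles on $C$, whose definition may be
found in Section~\ref{S:gauss}.

\begin{corollary}
\label{c:gauss}
Let $n\geq 1$, and let $p,q$ be integers satisfying \eqref{eq:range}.
Let $L$ and $M$ be line bundles on $C$ of degrees $p+n+2g-2$ and
$q+n+2g-2$, respectively. If $pq>gn^2$, then
$\Phi^0_{L,M},\ldots,\Phi^{n-1}_{L,M}$ are all surjective.
\end{corollary}

\noindent
This is optimal up to a shift of the two degrees by $g-1$; see
Remark~\ref{r:gauss}.

\bigskip
Theorem~\ref{t:main} falls short of the nefness of $D_\pm(t)$ for
large $t$, which we leave open. It does imply that a failure of
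nefness at a large integer $t$ would produce extremely negative
curves. Recall that a surface has \emph{bounded negativity} if the
self-intersections of its irreducible curves are bounded from below;
this is conjectured for all smooth complex projective surfaces, see
\cite{negative}.

\begin{theorem}
\label{t:bnc}
In the setting of Theorem~\ref{t:main}, let $t\geq t_0$ be a rational
number with denominator at most $e^{ct/8}$. If $T\subset C\times C$ is
an irreducible curve such that $D_\pm(t)\cdot T<0$, then
\[
  T^2\leq -2t^{-3}e^{ct/2}.
\]
In particular, if $C\times C$ has bounded negativity, then $D_+(t)$
and $D_-(t)$ are nef for all sufficiently large such $t$, among them
all sufficiently large integers.
\end{theorem}

\bigskip
Section~\ref{S:prelim} reviews earlier work and introduces the norms
that we shall use. The K\"ahler forms are constructed in
Section~\ref{S:kahler}, where Theorem~\ref{t:main} is proved. The
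remaining sections contain the applications: to integral classes
(Section~\ref{S:integral}), to Gaussian maps (Section~\ref{S:gauss}),
and to classes of square zero (Section~\ref{S:bnc}).

Varieties are complex, except in Section~\ref{p:outside}. The class of
a divisor is always its numerical class, which we identify with a
class in real cohomology.

\section{Preliminary results}
\label{S:prelim}

\subsection{Earlier results on the nef cone}

By pulling back the theta divisor under the maps $(x,y)\mapsto mx\pm
ny$ from $C\times C$ to the Jacobian, one finds $b_\pm(t)\leq g^2/t$.
This is dual to the Castelnuovo--Weil estimate. The following
improvement is quoted for comparison only.

\begin{theorem}[Vojta \cite{vojta}, Rabindranath \cite{rabindranath};
see {\cite[Remark~3.3]{FM}}]
\label{t:vojta}
For every curve $C$ of genus $g\geq 2$ and all $s>0$, the classes
\[
  \left(\frac g s+(g-1)s\right)f_1+sf_2\pm P
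\]
are nef.
\end{theorem}

Letting $s\to 0$ gives \eqref{eq:vojta-asympt}. In the notation of
Theorem~\ref{t:integral}, one obtains $\tau^2\leq 4gpq+4g(g-1)q^2$ for
pseudo-effective classes, and the nefness of $D=pf_1+qf_2+kP$ when
$D^2\geq(2g-2)q^2$. The terms in $q^2$ come from the adjunction
formula and are present however large $p$ is.
Theorem~\ref{t:integral} removes them, for nefness as long as $D^2>0$.

For very general curves, degeneration methods yield some nef classes
of square zero. The class $D_-(\sqrt g)$ is nef if $g$ is a perfect
square, by Kouvidakis \cite{kouvidakis}. Ciliberto--Kouvidakis
\cite{CK} and Ross \cite{ross} reduced its nefness for $g\geq 10$ to
Nagata's conjecture, a proof of which has recently been released; see
\cite{openai,tevelev}. Fulger and Murayama \cite{FM} proved that
$D_-(1)$ and $D_-(g)$ are nef if $g\geq 3$. None of these statements
holds for all curves; see Section~\ref{p:outside}.

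\subsection{A scale of norms}
\label{s:norms}

Let $X$ and $Y$ be compact Riemann surfaces. We fix a finite set
$\mathcal Z$ of real-analytic complex vector fields on $X$, stable
under conjugation, and we let them act on functions on $X\times Y$
through the first variable. For a smooth complex-valued function $u$
on $X\times Y$ and $\rho\geq 0$, we set
\[
  |u|_n=\max_{Z_1,\ldots,Z_n\in\mathcal Z}\
  \sup_{X\times Y}|Z_1\cdots Z_n u|,
  \qquad
  \|u\|_\rho=\sum_{n\geq 0}\frac{\rho^n}{n!}\,|u|_n\in[0,+\infty].
\]
Thus $\|u\|_\rho$ is non-decreasing in $\rho$, one has
$\|u\|_0=\sup|u|$, and $\|\bar u\|_\rho=\|u\|_\rho$. If $u$ depends
only on the second variable, then $\|u\|_\rho=\sup|u|$ for all $\rho$.
Norms of this kind are classical, see \cite{nelson}; we include the
proof of the properties we need.

\begin{lemma}
\label{l:norms}
Let $u,v$ be smooth functions on $X\times Y$.
\begin{enumerate}[label={\rm(\roman*)}]
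\item One has $\|uv\|_\rho\leq\|u\|_\rho\|v\|_\rho$.
\item If $Z\in\mathcal Z$ and $0<\sigma\leq\rho$, then
  $\|Zu\|_{\rho-\sigma}\leq\sigma^{-1}\|u\|_\rho$.
\item If $\|u-1\|_\rho\leq\frac12$, then $u$ has no zero and
  $\|1/u\|_\rho\leq 2$.
\item If $u$ is the pull-back of a real-analytic function on $X$, then
  $\|u\|_\rho<\infty$ for some $\rho>0$.
\item Let $S$ be a continuous linear endomorphism of $C^\infty(Y)$
  such that $\sup|Sv|\leq M\sup|v|$ for all $v\in C^\infty(Y)$. If we
  apply $S$ on each fibre $\{x\}\times Y$, then
  $\|Su\|_\rho\leq M\|u\|_\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Leibniz rule gives $|uv|_n\leq\sum_k\binom nk|u|_k|v|_{n-k}$,
whence (i). For (ii), use $|Zu|_n\leq|u|_{n+1}$ and the inequality
$(n+1)\sigma(\rho-\sigma)^n\leq\rho^{n+1}$, which follows from the
binomial formula.

For (iii), $u$ has no zero since $\sup|u-1|\leq\frac12$. Let
$\|\cdot\|'$ be a partial sum of the series defining $\|\cdot\|_\rho$.
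It is finite on smooth functions and satisfies (i), so the identity
$1/u=1+(1-u)/u$ gives $\|1/u\|'\leq 1+\frac12\|1/u\|'$. All partial
sums for $1/u$ are therefore at most $2$.

For (iv), by compactness there is an $r>0$ such that, around each
point of $X$ and in one of finitely many real-analytic charts, $u$ and
the coefficients of the fields in $\mathcal Z$ extend to uniformly
bounded holomorphic functions on a complex bidisc of radius $r$. We
apply Cauchy's inequality $n$ times, decreasing the radius by $r/n$
each time. This gives constants $M_1,M_2$ such that
$|u|_n\leq M_1(M_2n)^n\leq M_1(eM_2)^n n!$ for all $n$, and it
suffices to take $\rho<1/(eM_2)$.

Finally, an operator $S$ as in (v) preserves $C^\infty(X\times Y)$ and
commutes with differentiation along $X$, so that $|Su|_n\leq M|u|_n$.
\end{proof}

\section{K\"ahler forms close to a fibre}
\label{S:kahler}

We shall prove Theorem~\ref{t:main} in the following more general
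form. Let $X$ and $Y$ be smooth projective curves, and let $f_1$ and
$f_2$ be the classes of $\{\mathrm{pt}\}\times Y$ and
$X\times\{\mathrm{pt}\}$. A real class $\gamma$ of type $(1,1)$
orthogonal to $f_1$ and $f_2$ lies in $H^1(X)\otimes H^1(Y)$, and it
induces a linear map
\[
  \gamma^*\colon H^0(Y,K_Y)\longrightarrow H^0(X,K_X).
\]

\begin{theorem}
\label{t:product}
Let $\gamma\in H^{1,1}(X\times Y,\R)$ be orthogonal to $f_1$ and
$f_2$, and assume that the forms in the image of $\gamma^*$ have no
common zero on $X$. Set $d=-\gamma^2/2$. Then there exist $c,t_0>0$
such that for all $t\geq t_0$, the class
\[
  tf_1+\left(\frac d t+e^{-ct}\right)f_2+\gamma
\]
contains a K\"ahler form.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:main}, given
Theorem~\ref{t:product}]
Take $X=Y=C$ and $\gamma=\pm P$, so that $d=g$. The class $P$ is the
K\"unneth component of the diagonal in $H^1\otimes H^1$; hence
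$\gamma^*$ is the identity up to sign. The assumption holds because
the canonical series is base-point-free. The K\"ahler classes in the
real N\'eron--Severi space are nef and form an open set, so they are
ample by Kleiman's theorem \cite[Theorem~1.4.23]{lazarsfeld}.
\end{proof}

\begin{noname}[Origin of the method]
We look for a form $\Omega$ in the class
$df_1+\epsilon\gamma+\epsilon^2f_2$, with $\epsilon$ small, that is
positive in the direction of $X$ and almost satisfies $\Omega^2=0$.
On a product with a Riemann surface, this homogeneous Monge--Amp\`ere
equation is the Wess--Zumino--Witten equation considered by Donaldson
\cite{donaldson}. Its approximate solutions on fibrations have been
related to the asymptotic semistability of direct images by Finski
\cite{finski}. Solving a geometric equation order by order on a
surface with small fibres is the adiabatic method, used for instance
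by Fine \cite{fine} for metrics of constant scalar curvature. To reach
an exponentially small error, we perform a number of steps
proportional to $1/\epsilon$, giving up a fraction of the radius of
analyticity at each of them. This device comes from Neishtadt's
averaging theorem \cite{neishtadt}. No result from these articles is
needed below.
\end{noname}

\subsection{Setup of the proof of Theorem~\ref{t:product}}

Forms and functions on $X$ or $Y$ are pulled back to $X\times Y$
without change of notation. Let $\beta_1,\ldots,\beta_r$ be a basis of
$H^0(Y,K_Y)$, orthonormal for the Hermitian product
$i\int_Y\beta\wedge\bar\beta'$. By the K\"unneth and Hodge
decompositions, $\gamma$ is the class of a form
\[
  \eta=i\sum_{j=1}^r
  \left(\beta_j\wedge\bar\alpha_j+\alpha_j\wedge\bar\beta_j\right),
\]
where $\alpha_1,\ldots,\alpha_r\in H^0(X,K_X)$ span the image of
$\gamma^*$. By assumption,
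\[
  \mu=i\sum_j\alpha_j\wedge\bar\alpha_j
\]
is then a positive, real-analytic area form on $X$. We also fix a
smooth positive area form $\nu$ on $Y$ with $\int_Y\nu=1$. In local
holomorphic coordinates $x$ on $X$ and $y$ on $Y$, we write
\[
  \alpha_j=a_j\,dx,\qquad \beta_j=a'_j\,dy,\qquad
  \mu=m\,i\,dx\wedge d\bar x,\qquad \nu=m'\,i\,dy\wedge d\bar y,
\]
so that $m=\sum_j|a_j|^2$.

\begin{noname}[Operators along $X$]
The expressions
\[
  V_j=\frac{\bar a_j}{m}\,\partial_x,\qquad
  \kappa_{jk}=\frac{\bar a_ja_k}{m},\qquad
  \Lambda=\frac1m\,\partial_x\partial_{\bar x}
\]
do not depend on the coordinate. They define real-analytic vector
fields $V_j$, real-analytic functions $\kappa_{jk}$, and a real
differential operator $\Lambda$ on $X$. The matrix $(\kappa_{jk})$ is
Hermitian with trace $1$, and one has
\begin{equation}
\label{eq:V}
  \partial_{\bar x}=\sum_j\bar a_j\bar V_j
  \qquad\text{and}\qquad
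  \Lambda=\sum_jV_j\bar V_j.
\end{equation}
The first identity is clear. For the second one, the first-order term
of $\sum_jV_j\bar V_j$ vanishes because the $\bar a_j$ are
antiholomorphic, so that
\[
  \sum_j\bar a_j\,\partial_x(a_j/m)
  =\partial_x\Bigl(\sum_j|a_j|^2/m\Bigr)=0.
\]
We shall use the norms of Section~\ref{s:norms} attached to
$\mathcal Z=\{V_1,\bar V_1,\ldots,V_r,\bar V_r\}$.
\end{noname}

\begin{noname}[Operators along $Y$]
\label{p:opY}
We choose finitely many smooth vector fields $W_l$ of type $(1,0)$ on
$Y$ such that, writing locally $W_l=z_l\partial_y$, one has
\begin{equation}
\label{eq:W}
  \sum_l|z_l|^2=1/m'.
\end{equation}
To obtain them, multiply the local fields $(m')^{-1/2}\partial_y$ of a
finite atlas by cut-off functions whose squares add up to $1$.

For $w\in C^\infty(Y)$, we set $\I w=\int_Yw\,\nu$, and we let $\G w$
be the unique function such that
\[
  i\partial\bar\partial\,\G w=(w-\I w)\,\nu
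  \qquad\text{and}\qquad \I\G w=0.
\]
The Green operator $\G$ is real and continuous on $C^\infty(Y)$. Its
kernel is $O(1+|\log\operatorname{dist}|)$ and the gradient of its
kernel is $O(1/\operatorname{dist})$; see \cite[Theorem~4.13]{aubin}.
Both bounds are integrable in real dimension $2$, so $\G$ and the
operators $W_l\G$ are bounded for the supremum norm. The operator $\I$
has norm $1$. From now on we apply all these operators to functions on
$X\times Y$, fibre by fibre, as in Lemma~\ref{l:norms}(v).
\end{noname}

\subsection{Reduction to a fixed point problem}

Let $\epsilon>0$. For a smooth real function $w$ on $X\times Y$, we
define
\begin{align*}
  u_{jl}(w)&=\beta_j(W_l)+\epsilon\,\bar V_jW_l\G w,\\
  Q(w)&=\sum_{j,k,l}\kappa_{jk}\,u_{jl}(w)\,\overline{u_{kl}(w)}
  -\epsilon^2\,w\,\Lambda\G w.
\end{align*}
The function $Q(w)$ is smooth and real. The function
\[
  w_0=Q(0)=\frac{1}{mm'}\Bigl|\sum_j\bar a_ja'_j\Bigr|^2
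\]
does not depend on $\epsilon$, and since the $\beta_j$ are
orthonormal,
\begin{equation}
\label{eq:w0}
  \I w_0=\sum_j\kappa_{jj}=1.
\end{equation}
As $\eta^2=-2w_0\,\mu\wedge\nu$, we find in passing that
$d=\int_X\mu>0$.

\begin{lemma}
\label{l:form}
Let $w$ be a smooth real function on $X\times Y$ with $\I w=1$. Set
$h=\I Q(w)$, which is a function on $X$, and
$H=h+\epsilon^2\Lambda\G w$. Consider the closed real $(1,1)$-form
\[
  \Omega=h\mu+\epsilon\eta
  +\epsilon^2\left(\nu+i\partial\bar\partial\,\G w\right),
\]
where $\partial\bar\partial$ is taken on $X\times Y$.
\begin{enumerate}[label={\rm(\roman*)}]
\item For $s\in\R$, the form $\Omega+\epsilon^2s\nu$ is K\"ahler if
  $H>0$ and $hw-Q(w)+sH>0$ at every point.
\item The class of $\Omega$ is $df_1+\epsilon\gamma+\epsilon^2f_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Set $\varphi=\G w$, so that $m'+\varphi_{y\bar y}=m'w$. In the
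coordinates $(x,y)$, the Hermitian matrix of $\Omega+\epsilon^2s\nu$
is
\[
  \begin{pmatrix}
    mH & \epsilon\bar B\\
    \epsilon B & \epsilon^2m'(w+s)
  \end{pmatrix},
  \qquad\text{where}\quad
  B=\sum_j\bar a_ja'_j+\epsilon\varphi_{y\bar x}.
\]
By \eqref{eq:V}, one has
$B=\sum_j\bar a_j(a'_j+\epsilon\,\partial_y\bar V_j\varphi)$, hence
$z_lB=\sum_j\bar a_ju_{jl}(w)$. By \eqref{eq:W}, it follows that
\[
  \frac{|B|^2}{mm'}
  =\sum_{j,k,l}\kappa_{jk}\,u_{jl}(w)\,\overline{u_{kl}(w)}
  =Q(w)+\epsilon^2w\Lambda\varphi.
\]
The determinant of the matrix is thus
$\epsilon^2mm'\,(hw-Q(w)+sH)$, and (i) follows.

For $s=0$, the same computation gives
\[
  \Omega^2=2\epsilon^2\,(hw-Q(w))\,\mu\wedge\nu.
\]
Now $\I(hw-Q(w))=h-h=0$, so $\int\Omega^2=0$. On the other hand, the
class of $\Omega$ is $d'f_1+\epsilon\gamma+\epsilon^2f_2$ with
$d'=\int_Xh\mu$, and this has square $2\epsilon^2(d'-d)$. Therefore
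$d'=d$.
\end{proof}

In view of this lemma, we look for an approximate fixed point of the
map
\[
  F(w)=\frac{Q(w)}{\I Q(w)},
\]
which is defined whenever the denominator has no zero. Note that
$\I F(w)=1$, and that $F(0)=w_0$ by \eqref{eq:w0}.

\subsection{The contraction estimate}

By Lemma~\ref{l:norms}(iv), we may fix $\rho_0>0$ such that all the
$\|\kappa_{jk}\|_{\rho_0}$ are finite. Then
$w_0=\sum\kappa_{jk}\,\beta_j(W_l)\overline{\beta_k(W_l)}$ has finite
norm as well, and we set
\[
  R=1+\|w_0\|_{\rho_0}.
\]
In the expression of $Q$, each derivative along $X$ comes with a
factor $\epsilon$. For this reason $F$ is contracting, at the price of
a loss proportional to $\epsilon$ in the radius $\rho$.

\begin{lemma}
\label{l:contraction}
There exists a constant $\lambda\geq 1$, independent of $\epsilon$,
with the following property. Set $\sigma=\lambda\epsilon$, assume that
$\sigma\leq\rho\leq\rho_0$, and let $w,w'$ be smooth real functions
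with $\|w\|_\rho\leq R$ and $\|w'\|_\rho\leq R$. Then:
\begin{enumerate}[label={\rm(\roman*)}]
\item $|\I Q(w)-1|\leq\frac14$ and
  $|\epsilon^2\Lambda\G w|\leq\frac14$ at every point; in particular,
  $F(w)$ is defined;
\item $\|F(w)-F(w')\|_{\rho-\sigma}\leq\frac1{2R}\|w-w'\|_\rho$;
\item $\|F(w)-w_0\|_{\rho-\sigma}\leq\frac12$, and thus
  $\|F(w)\|_{\rho-\sigma}\leq R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M$ be an upper bound for the numbers $\|\kappa_{jk}\|_{\rho_0}$
and $\sup|\beta_j(W_l)|$, and for the norms of the operators $\G$ and
$W_l\G$ of Section~\ref{p:opY}. Let $\lambda\geq 1$ be arbitrary for
the moment. By Lemma~\ref{l:norms}(ii) and (v),
\begin{align*}
  \|u_{jl}(w)-u_{jl}(w')\|_{\rho-\sigma}
  &\leq M\lambda^{-1}\|w-w'\|_\rho,\\
  \|u_{jl}(w)\|_{\rho-\sigma}&\leq M(1+R).
\end{align*}
Using \eqref{eq:V}, and applying Lemma~\ref{l:norms}(ii) twice with
$\sigma/2$ in place of $\sigma$, we also get
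\begin{align*}
  \|\epsilon^2\Lambda\G(w-w')\|_{\rho-\sigma}
  &\leq 4rM\lambda^{-2}\|w-w'\|_\rho,\\
  \|\epsilon^2\Lambda\G w\|_{\rho-\sigma}&\leq 4rM\lambda^{-2}R.
\end{align*}
We expand the differences of products occurring in $Q(w)-Q(w')$; for
the last term of $Q$, this reads
\[
  w\,\Lambda\G w-w'\Lambda\G w'
  =(w-w')\,\Lambda\G w+w'\,\Lambda\G(w-w').
\]
The above four inequalities and Lemma~\ref{l:norms}(i) then provide a
constant $K\geq\max(1,4rM)$, depending only on $M$, $R$, $r$, and the
number of fields $W_l$, such that
\begin{equation}
\label{eq:lipQ}
  \|Q(w)-Q(w')\|_{\rho-\sigma}\leq K\lambda^{-1}\|w-w'\|_\rho.
\end{equation}

We now take $\lambda=2R(2+4R)K$, so that $KR/\lambda\leq\frac14$. This
gives the second inequality in (i). By \eqref{eq:lipQ} with $w'=0$, we
have $\|Q(w)-w_0\|_{\rho-\sigma}\leq\frac14$. Hence
$\|Q(w)\|_{\rho-\sigma}\leq R$, and by \eqref{eq:w0},
\[
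  \|\I Q(w)-1\|_{\rho-\sigma}\leq\tfrac14.
\]
This completes the proof of (i), and Lemma~\ref{l:norms}(iii) gives
$\|1/\I Q(w)\|_{\rho-\sigma}\leq 2$. The same bounds hold for $w'$.
From the identity
\[
  F(w)-F(w')=\frac{Q(w)-Q(w')}{\I Q(w)}
  -\frac{Q(w')\cdot\I\bigl(Q(w)-Q(w')\bigr)}{\I Q(w)\cdot\I Q(w')},
\]
we deduce that
\[
  \|F(w)-F(w')\|_{\rho-\sigma}
  \leq(2+4R)\,\|Q(w)-Q(w')\|_{\rho-\sigma}.
\]
Together with \eqref{eq:lipQ} and our choice of $\lambda$, this is
(ii). Taking $w'=0$ gives~(iii).
\end{proof}

\subsection{The iteration}

\begin{proof}[Conclusion of the proof of Theorem~\ref{t:product}]
We set
\[
  t_0=\max\left(8d,\frac{\lambda d}{\rho_0}\right)
  \qquad\text{and}\qquad
  c=\frac{\rho_0\log 2}{\lambda d}.
\]
Given $t\geq t_0$, let $\epsilon=d/t$, $\sigma=\lambda\epsilon$, and
$N=\lfloor\rho_0/\sigma\rfloor$, so that $N\geq 1$. Let
$\rho_n=\rho_0-n\sigma$; one has $\rho_n\geq\sigma$ for
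$0\leq n\leq N-1$.

Starting from $w_0$, Lemma~\ref{l:contraction}(i) and (iii) allow us
to define successively $w_n=F(w_{n-1})$ for $n=1,\ldots,N$. These are
smooth real functions with $\I w_n=1$ and $\|w_n\|_{\rho_n}\leq R$.
Moreover,
\begin{equation}
\label{eq:geometric}
  \|w_n-w_{n-1}\|_{\rho_n}\leq 2^{-n}
  \qquad\text{for } n=1,\ldots,N.
\end{equation}
Indeed, for $n=1$ this is part (iii) of the lemma. For $n\geq 2$ it
follows by induction from part (ii), applied to $w_{n-1}$ and
$w_{n-2}$ with $\rho=\rho_{n-1}$.

We apply Lemma~\ref{l:form} to $w=w_{N-1}$. By
Lemma~\ref{l:contraction}(i), we have $\frac34\leq h\leq\frac54$ and
$H\geq\frac12$. Since $Q(w)=hw_N$, inequality \eqref{eq:geometric}
gives
\[
  |hw-Q(w)|=h\,|w_{N-1}-w_N|\leq\tfrac54\cdot 2^{-N}.
\]
Thus for $s=4\cdot 2^{-N}$, the function $hw-Q(w)+sH$ is everywhere
positive, and $\Omega+\epsilon^2s\nu$ is a K\"ahler form. After
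division by $\epsilon$, its class is
\[
  tf_1+\left(\frac dt+\frac{ds}{t}\right)f_2+\gamma.
\]
Finally, $N>\rho_0t/(\lambda d)-1$, hence
$ds/t\leq(8d/t)\,e^{-ct}\leq e^{-ct}$. Adding a non-negative multiple
of $\nu$, we obtain a K\"ahler form in the required class.
\end{proof}

\begin{remark}
In the situation of Theorem~\ref{t:main}, $\mu/g$ is the Arakelov
measure of $C$, and $w_0\,\mu\wedge\nu$ is the squared modulus of the
Bergman kernel. The iteration stops after $N$ steps because the radius
$\rho_0$ has been used up. We make no claim about the existence of an
actual fixed point of $F$.
\end{remark}

\section{Integral classes with unbalanced bidegree}
\label{S:integral}

Here we derive Theorem~\ref{t:integral}, and we comment on its
assumptions. The constants $c$ and $t_0$ are those of
Theorem~\ref{t:main}.

\begin{lemma}
\label{l:range}
There exists an $A>0$ such that for all integers $p,q$ satisfying
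\eqref{eq:range}, setting $t=\sqrt{gp/q}$, one has
\[
  q\leq p,\qquad t\geq t_0,\qquad\text{and}\qquad 5gp^2<e^{ct}.
\]
\end{lemma}

\begin{proof}
Condition \eqref{eq:range} gives
$t\geq\sqrt{gA}\,\log(q+1)\geq\sqrt{gA}\,\log 2$. If $A$ is large
enough, this implies the first two inequalities, as well as
$5t^4<e^{ct/2}$. If in addition $c\sqrt{gA}\geq 4$, then
$q^2\leq e^{ct/2}$. Therefore $5gp^2=5q^2t^4/g<e^{ct}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:integral}]
Let $A$ and $t$ be as in Lemma~\ref{l:range}. Assume that $D$ is
pseudo-effective. Intersecting it with the two ample classes of
Theorem~\ref{t:main}, we get
\[
  |\tau|\leq qt+\frac{gp}{t}+pe^{-ct}=2\sqrt{gpq}+pe^{-ct}.
\]
We square this and use $q\leq p$:
\[
  \tau^2\leq 4gpq+(4\sqrt g+1)\,p^2e^{-ct}<4gpq+1.
\]
Both $\tau^2$ and $4gpq$ are integers, so (a) is proved.

Let now $D=pf_1+qf_2+kP$ with $k\in\Z$. Then $\tau=2gk$ and
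$D^2=2(pq-gk^2)$. If $D$ is pseudo-effective, then $D^2\geq 0$ by (a).
Conversely, if $D^2\geq 0$, then $D$ lies in the closure of the
positive cone because $D\cdot(f_1+f_2)>0$, and it is pseudo-effective
by Riemann--Roch.

An ample class has positive square. It remains to see that $D$ is
ample if $pq-gk^2\geq 1$. This is clear when $k=0$. Otherwise
$0<|k|<\sqrt{pq/g}\leq p$, so $t'=p/|k|$ is larger than $t$. We have
\[
  \frac{1}{|k|}\,D=t'f_1+\frac{q}{|k|}\,f_2\pm P,
\]
and
\[
  \frac q{|k|}-\frac g{t'}=\frac{pq-gk^2}{p|k|}\geq\frac1{p^2}
  >e^{-ct}>e^{-ct'}.
\]
By Theorem~\ref{t:main} applied to $t'$, the class $D/|k|$ is the sum
of an ample class and a positive multiple of $f_2$; hence it is ample.
\end{proof}

\begin{noname}[Remarks on the assumptions]
\label{p:outside}
Some lower bound on $p/q$ is necessary in Theorem~\ref{t:integral}.
The diagonal has class $f_1+f_2+P$, and if $C$ is hyperelliptic, the
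graph of the involution has class $f_1+f_2-P$. Both have
$\tau^2=4g^2pq$. They meet $D_+(t)$ and $D_-(t)$, respectively, in
degree $t+g/t-2g$, which is negative for $1\leq t\leq g$. We do not
know whether the logarithmic factor in \eqref{eq:range} is necessary;
it could be dropped if the classes $D_\pm(t)$ were nef for all
large~$t$.

Theorems~\ref{t:main} and~\ref{t:integral} are false in positive
characteristic. Let $C$ be a maximal curve of genus $g\geq 2$ over the
field with $\ell^2$ elements, so that the Frobenius endomorphism acts
on the Jacobian as multiplication by $-\ell$. The graph of its $n$th
iterate has $q=1$, $p=\ell^{2n}$, and $\tau^2=4g^2pq$, for all $n$.
\end{noname}

\section{Higher Gaussian maps}
\label{S:gauss}

\begin{noname}[The maps $\Phi^k_{L,M}$]
Let $L$ and $M$ be line bundles on $C$, and let $k\geq 0$. The
conormal bundle of the diagonal is $K_C$, so restriction to $\Delta$
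defines a map
\[
  \Phi^k_{L,M}\colon
  H^0\bigl(C\times C,(L\boxtimes M)(-k\Delta)\bigr)
  \longrightarrow H^0\bigl(C,L\otimes M\otimes K_C^{\otimes k}\bigr),
\]
whose kernel is the source of $\Phi^{k+1}_{L,M}$. For $k=0$ this is
the multiplication map, and for $k=1$ it is the usual Gaussian map;
see \cite{wahl,BEL}. The map $\Phi^k_{L,M}$ is surjective as soon as
$H^1\bigl((L\boxtimes M)(-(k+1)\Delta)\bigr)=0$.
\end{noname}

\begin{proof}[Proof of Corollary~\ref{c:gauss}]
For $0\leq j\leq n$, the line bundle
$(L\boxtimes M)(-j\Delta)\otimes K_{C\times C}^{-1}$ has class
\[
  E_j=(p+n-j)f_1+(q+n-j)f_2-jP.
\]
The class $E_0$ is ample. So is $E_n$ by Theorem~\ref{t:integral}(b),
since $E_n^2=2(pq-gn^2)>0$. The other classes $E_j$ are convex
combinations of these two, hence ample as well. By Kodaira vanishing,
$H^1\bigl((L\boxtimes M)(-j\Delta)\bigr)=0$ for $j=1,\ldots,n$, as
required.
\end{proof}

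\begin{remark}
\label{r:gauss}
The line bundles $L$, $M$, and $L\otimes M\otimes K_C^{\otimes k}$ in
Corollary~\ref{c:gauss} are non-special, and Riemann--Roch gives
\[
  h^0(L)\,h^0(M)-\sum_{k=0}^{n-1}
  h^0\bigl(L\otimes M\otimes K_C^{\otimes k}\bigr)
  =(p+g-1)(q+g-1)-gn^2.
\]
The conclusion of the corollary therefore requires
$(p+g-1)(q+g-1)\geq gn^2$. For comparison, Theorem~\ref{t:vojta} leads
to the sufficient condition $pq\geq gn^2+(g-1)q^2$, and the criterion
of Bertram, Ein, and Lazarsfeld \cite{BEL} concerns line bundles which
both have degree at least $n(g+1)$.
\end{remark}

\section{Classes of square zero and bounded negativity}
\label{S:bnc}

We end with the proof of Theorem~\ref{t:bnc}. It plays integrality
against the Hodge index theorem, in the spirit of the relation between
bounded negativity and denominators of Zariski decompositions found by
Bauer, Pokora, and Schmitz \cite{BPS}.

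\begin{proof}[Proof of Theorem~\ref{t:bnc}]
Write $D=D_\pm(t)$. We have $D\cdot T<0$, whereas
$(D+e^{-ct}f_2)\cdot T>0$ by Theorem~\ref{t:main}. So there is a
number $s$ with $0<s<e^{-ct}$ such that $E=D+sf_2$ is orthogonal to
$T$. Since $D^2=0$ and $D\cdot f_2=t$, we have $E^2=2st>0$ and
$D\cdot E=st$. The class $D_0=D-\frac12E$ is thus orthogonal to $E$,
and $D_0^2=-st/2$.

By the Hodge index theorem, the intersection form is negative definite
on $E^\perp$. The Cauchy--Schwarz inequality in this space gives
\[
  (D\cdot T)^2=(D_0\cdot T)^2\leq\frac{st}{2}\cdot(-T^2).
\]
On the other hand, write $t=m/n$ with $m,n$ positive integers and
$n\leq e^{ct/8}$. The class $mnD=m^2f_1+gn^2f_2\pm mnP$ is integral,
so $|D\cdot T|\geq 1/(mn)=1/(tn^2)$. We conclude that
\[
  -T^2\geq\frac{2}{st^3n^4}\geq\frac{2e^{ct/2}}{t^3}.
\]
The right-hand side tends to infinity with $t$. If $C\times C$ has
bounded negativity, there is therefore no such curve $T$ for large
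$t$, and $D$ is nef.
\end{proof}

\end{document}
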